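\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[hmargin=1.4in,vmargin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\M}{\mathcal M}
\newcommand{\I}{\mathcal I}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\p}[1]{\bigskip\noindent\emph{#1.}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Sp}{Sp}

\title{The normal closure of an arbitrary mapping class in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Johnson and Chen--Chen--Lanier determined the normal closure of a bounding pair map. We describe the normal closure of an arbitrary set of mapping classes when the genus is allowed to grow. Up to a central factor, it is the kernel of the action on a quotient of the fundamental group of the unit tangent bundle. This classifies the normal subgroups of the stable mapping class group in the way that Bass classified those of the stable general linear group. For normal closures in the Torelli group with nilpotent quotient, the description holds in each sufficiently large genus.
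\end{abstract}

\maketitle

\section{Introduction}

Johnson proved that one genus $1$ bounding pair map normally generates the Torelli group in genus at least $3$ \cite{J79}. Chen, Chen and Lanier \cite{CCL} then treated a bounding pair map of any genus $n\le g-2$. Its normal closure in the mapping class group $\M_g$ is $[\Ch_g[2n],\M_g]$, where $\Ch_g[2n]$ consists of the Torelli elements whose Chillingworth class is divisible by $2n$. Thus the normal closure is cut out by a congruence condition, up to a central factor. One would like to know whether this is special to bounding pair maps. What is the normal closure of an arbitrary mapping class?

Let $S_1\subset S_2\subset\cdots$ be surfaces of genus $1,2,\dots$ with one boundary component, and let $S$ be their union. Write $\M_g$ and $\I_g$ for the mapping class group and the Torelli group of $S_g$, and set $\M=\bigcup\M_g$ and $\I=\bigcup\I_g$. With a basepoint at infinity, $\M$ acts on $\pi=\pi_1(S)$ and on the fundamental group $\Pi=\pi_1(UTS)$ of the unit tangent bundle. An $\M$-invariant normal subgroup $R$ of $\Pi$ determines two normal subgroups of $\M$:
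\begin{align*}
C(R)&=\text{the kernel of the action of $\M$ on }\Pi/R,\\
E(R)&=\text{the normal closure of the handle pushes along elements of }R.
\end{align*}
A \emph{handle push} drags one foot of a handle around a loop; see Section~\ref{sec:push}. Conversely, the \emph{level} of a normal subgroup $N$ of $\M$ is the invariant normal subgroup
\[
[N,\Pi]=\langle\, f(x)x^{-1}\ :\ f\in N,\ x\in\Pi\,\rangle ,
\]
and $[N,\pi]$ is defined likewise. If $N$ is the normal closure of $f\in\M_h$, its level is the smallest invariant normal subgroup containing the finitely many words $f(x)x^{-1}$, where $x$ runs over generators of $\Pi_h=\pi_1(UTS_h)$.

\begin{theorem}[\textbf{First description of a normal closure}]\label{thm:first}
Let $X$ be any subset of $\M$, let $N$ be its normal closure, and let $R$ be the level of $N$. Then
\[
[N,\M]=E(R)=[C(R),\M]\qquad\text{and}\qquad N=[C(R),\M]\,\langle X\rangle .
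\]
If $X\subset\I$, then $C(R)$ is also the kernel of the action of $\M$ on $\pi/[N,\pi]$.
\end{theorem}

The central factor $C(R)/N$ cannot be seen on any fixed subsurface: the orbits of $N$ are given exactly by congruences.

\begin{theorem}[\textbf{Second description of a normal closure}]\label{thm:second}
Let $N$ be a normal subgroup of $\M$ of level $R$, let $f,f'\in\M$, and let $h\ge1$. There is $u\in N$ such that $uf$ and $f'$ agree on $\Pi_h$ if and only if
\[
f(x)\equiv f'(x)\pmod R\qquad\text{for all }x\in\Pi_h .
\]
\end{theorem}

Theorem~\ref{thm:first} gives a classification of all normal subgroups of $\M$.

\begin{corollary}\label{cor:class}
An invariant normal subgroup $R$ of $\Pi$ is a level if and only if $R=[E(R),\Pi]$. A subgroup $N$ of $\M$ is normal if and only if
\[
E(R)\le N\le C(R)
\]
for some level $R$. This level is unique, and $C(R)/E(R)$ is the center of $\M/E(R)$.
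\end{corollary}

This has the form of Bass's theorem \cite{Bass} that each normal subgroup of the stable group $GL(A)$ lies between $E(A,\mathfrak a)$ and $GL(A,\mathfrak a)$ for a unique ideal $\mathfrak a$. The group $C(R)/E(R)$ corresponds to the relative $K_1$. For the level of a genus $n$ bounding pair map, the results of \cite{CCL} compute this group: it is cyclic of order $n$ or $n/2$, and is detected by the Casson--Morita invariant.

We also obtain a necessary and sufficient version of Johnson's theorem. Let $\ncl{X}_g$ denote the normal closure of $X$ in $\M_g$.

\begin{corollary}\label{cor:gen}
Let $X\subset\M$ be finite, with normal closure $N$.
\begin{enumerate}
\item $\ncl{X}_g=\M_g$ for all large $g$ if and only if $\pi/[N,\pi]$ is trivial.
\item Suppose $X\subset\I$. Then $\ncl{X}_g=\I_g$ for all large $g$ if and only if $\pi/[N,\pi]$ is abelian.
\end{enumerate}
\end{corollary}

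Under a nilpotence hypothesis, no stabilization is needed in Theorem~\ref{thm:first}.

\begin{theorem}[\textbf{Description in a fixed genus}]\label{thm:fixed}
Let $X\subset\I$ be finite, let $N$ be its normal closure in $\M$, and let $C_g$ be the kernel of the action of $\M_g$ on $\pi/[N,\pi]$. Suppose that $\I/N$ is nilpotent, which is the case whenever $\pi/[N,\pi]$ is nilpotent. Then for all large $g$,
\[
\ncl{X}_g=[C_g,\M_g]\,\langle X\rangle ,
\]
and this group is finitely generated.
\end{theorem}

As an illustration we compute one family explicitly. Let $e:\I_g\to H_1(S_g;\Z)$ be the Chillingworth homomorphism, whose image is $2H_1(S_g;\Z)$, and set $\Ch_g[2n]=e^{-1}(2nH_1(S_g;\Z))$ for $n\ge0$. By a \emph{bounding multitwist} we mean a nontrivial product of bounding pair maps whose curves are pairwise disjoint or equal. We write it as $f=\prod_c T_c^{k_c}$ with distinct curves $c$ and nonzero exponents $k_c$. Define $n(f)\ge0$ by requiring that $e(f)$ be $2n(f)$ times a primitive vector.

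\begin{corollary}\label{cor:bp}
There is a constant $g_0$ with the following property. Let $g\ge g_0$, and let $f\in\I_g$ be a bounding multitwist, no two of whose curves cobound a pair of pants with $\partial S_g$. If the greatest common divisor of the exponents of $f$ is $1$, then
\[
\ncl{f}_g=\big[\Ch_g[2n(f)],\M_g\big]\,\langle f\rangle .
\]
For any exponents, $\ncl f_g=\I_g$ if and only if $n(f)=1$.
\end{corollary}

There are also consequences for other surfaces.

\begin{corollary}\label{cor:other}
\leavevmode
\begin{enumerate}
\item (closed surfaces) A bounding multitwist on a closed surface of genus $g\ge g_0$ normally generates the Torelli group if and only if its exponents have greatest common divisor $1$ and $\gcd(n(f),g-1)=1$. Here $f$ is the multitwist on $S_g$ obtained by deleting a disk disjoint from the curves.
\item (infinite genus) Let $L$ be a closed normal subgroup of the full mapping class group $\Map(S)$ of the one-ended surface $S$. Then $L\cap\M=C(R)$ for a unique level $R$, and $L$ is central modulo the closure of $C(R)$. Every level occurs.
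\end{enumerate}
\end{corollary}

Let us be clear about what is not proved. Without the nilpotence hypothesis we do not know whether the description holds in a fixed genus, and we do not solve the congruence subgroup problem for $\M_g$. Levels are characterized by a closure condition and are not enumerated. The genus bounds in Theorem~\ref{thm:fixed} and Corollary~\ref{cor:bp} are not explicit. The first of these must depend on $X$, since a genus $g-1$ bounding pair map normally generates only the disk-pushing subgroup of $\M_g$ \cite[Proposition~5.1]{CCL}.

The scheme of comparing a normal subgroup with an elementary subgroup by taking commutators is Bass's. Commutators with Dehn twists are the basis of the normal generation criteria of Lanier and Margalit \cite{LM}. Pushing subgroups have been used to study finite index subgroups by Putman and Wieland \cite{PW} and by Klukowski \cite{Kl}. Orbits of curves were determined in a fixed genus by Johnson for the Torelli group \cite{J80b} and by Church for the Johnson kernel \cite{Church}; these are the models for Theorem~\ref{thm:second}. Calegari and Chen \cite{CC} studied normal subgroups of big mapping class groups in finite genus. Theorem~\ref{thm:fixed} relies on a theorem of Church and Putman \cite{CP}.

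\p{Outline}
In Section~\ref{sec:push} we express Dehn twists in terms of handle pushes. Section~\ref{sec:main} derives the two descriptions and the classification from this. Section~\ref{sec:fixed} passes to a fixed genus. Section~\ref{sec:bp} treats bounding multitwists and normal generation, and Section~\ref{sec:other} treats closed surfaces and infinite genus.

\section{Handle pushes}\label{sec:push}

\subsection{The pushing homomorphism}
We write $[x,y]=xyx^{-1}y^{-1}$, and $\gamma_jG$ for the lower central series of a group $G=\gamma_1G$. Take $S_g$ to lie in the interior of $S_{g+1}$. Fix an embedded ray $\rho$ from $\partial S_1$ to infinity that crosses each $\partial S_g$ once, at a point $*_g$. We base $\pi_g=\pi_1(S_g)$ at $*_g$, and $\Pi_g$ at the tangent direction of $\rho$ there. Transport along $\rho$ gives $\pi=\bigcup\pi_g$ and $\Pi=\bigcup\Pi_g$, compatibly with the actions of the groups $\M_g$. The kernel of $\Pi\to\pi$ is generated by the class $z$ of a fiber, which is central and fixed by $\M$. A \emph{lasso} in $S_g$ is an oriented simple closed curve with an embedded arc joining it to $*_g$. It represents an element of $\pi_g$.

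A \emph{handle for $S_h$} is a triple $(a,b,\eta)$. Here $a$ and $b$ are simple closed curves in $S\setminus S_h$ meeting once transversely, and $\eta$ is an embedded arc from $a\setminus b$ to $*_h$ whose interior misses $S_h\cup a\cup b$. Cut $S$ along $a$, and glue a disk to the boundary circle at which $\eta$ begins. Given $x\in\Pi_h$, drag this disk along $\eta$, around $x$, and back along $\eta$. Then remove the disk and reglue along $a$. With a suitable convention for the direction of dragging, this defines a homomorphism
\[
P:\Pi_h\longrightarrow\M .
\]
The elements $P(x)$ are the handle pushes. We use three standard properties of disk-pushing maps \cite[Section~4.2]{FM}.
\begin{enumerate}
\item[(P1)] If $f\in\M_h$, then $fP(x)f^{-1}=P(f(x))$. Hence
\[
[f,P(x)]=P\big(f(x)x^{-1}\big).
\]
\item[(P2)] We have $P(z)=T_a^{\pm1}$. If $x$ projects to a lasso with curve $c$, then $P(x)=(T_{c'}T_c^{-1})^{\pm1}T_a^j$ for some $j$. Here $c'$ is the band sum of $c$ and $a$ along the arc of the lasso followed by $\eta$.
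\item[(P3)] Any two handles for $S_h$ differ by a mapping class supported outside $S_h$, so they give conjugate homomorphisms. If $k>h$, the homomorphism given by a handle for $S_k$ restricts on $\Pi_h$ to the one given by a handle for $S_h$, obtained by extending $\eta$ along $\rho$.
\end{enumerate}
The group $E(R)$ is the normal closure of the subgroups $P(R\cap\Pi_h)$ for $h\ge1$. By (P3), it does not depend on the handles chosen.

\subsection{Recovering Dehn twists from handle pushes}

\begin{proposition}\label{prop:generate}
Let $\Sigma\subset S\setminus S_h$ be a compact subsurface of positive genus with one boundary component, and let $\zeta$ be an embedded arc from $\partial\Sigma$ to $*_h$ whose interior misses $\Sigma\cup S_h$. Let $Y$ be a regular neighborhood of $S_h\cup\zeta\cup\Sigma$, and let $P$ be given by a handle in $\Sigma\cup\zeta$. Then $\Mod(Y)$ is generated by $P(\Pi_h)$ and $\Mod(\Sigma)$.
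\end{proposition}

\begin{proof}
Let $\Gamma\le\Mod(Y)$ be the group that they generate. Take a lasso in $S_h$ with curve $c$, and let $c'$ be as in (P2). Then $u=T_{c'}T_c^{-1}$ lies in $\Gamma$, and so does $T_b$. The curve $c'$ meets $b$ once, so
\[
T_{c'}T_bT_{c'}=T_bT_{c'}T_b .
\]
The curve $c$ is disjoint from $b$ and $c'$, so $T_c$ commutes with $T_b$ and $u$. Substituting $T_{c'}=uT_c$ puts two copies of $T_c$ on the left and one on the right. Therefore
\[
T_c=(uT_bu)^{-1}(T_buT_b)\in\Gamma ,
\]
and $T_{c'}=uT_c\in\Gamma$ as well.

The group $\Mod(Y)$ is generated by the twists about the Lickorish curves \cite[Section~4.4]{FM}. These are a geometric symplectic basis $a_i,b_i$ together with band sums $c_i$ of $a_i$ and $a_{i+1}$. By the change of coordinates principle, we can choose them so that $(a_{h+1},b_{h+1})=(a,b)$, the curve $c_h$ has the form $c'$ for a lasso with curve $a_h$, and every other curve lies in $S_h$ or in $\Sigma$. All of these twists lie in $\Gamma$.
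\end{proof}

\begin{corollary}\label{cor:central}
Let $h<g$, let $P:\Pi_h\to\M_g$ be given by a handle inside $S_g$, and let $W$ be a normal subgroup of $\M_g$. An element $f\in\M_h$ is central in $\M_g/W$ if and only if $P(f(x)x^{-1})\in W$ for all $x\in\Pi_h$.
\end{corollary}

\begin{proof}
By (P1), the condition says that $f$ commutes with $P(\Pi_h)$ modulo $W$. Choose $\Sigma$ and $\zeta$ containing the handle so that the surface $Y$ of Proposition~\ref{prop:generate} is isotopic to $S_g$. Since $f$ commutes with $\Mod(\Sigma)$, the result follows.
\end{proof}

\section{Proving the two descriptions}\label{sec:main}

\subsection{Proof of Theorem~\ref{thm:first}}
Let $N$ be a normal subgroup of $\M$ and let $R=[N,\Pi]$. We will show that
\begin{equation}\label{eq:chain}
[N,\M]\le[C(R),\M]\le E(R)\le[N,\M].
\end{equation}
The first inclusion holds because $N$ acts trivially on $\Pi/R$.

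For the second, let $f\in C(R)$, and choose $h$ with $f\in\M_h$. For each $x\in\Pi_h$ we have $f(x)x^{-1}\in R\cap\Pi_h$, and so $P(f(x)x^{-1})\in E(R)$. By Corollary~\ref{cor:central}, $f$ commutes with $\M_g$ modulo $E(R)$ for every $g>h$.

For the third, let $r\in R\cap\Pi_h$. For some $k\ge h$, the element $r$ is a product of elements $(f(x)x^{-1})^{\pm1}$ with $f\in N\cap\M_k$ and $x\in\Pi_k$. Let $P$ be given by a handle for $S_k$. By (P1), $P(r)$ is a product of commutators $[f,P(x)]^{\pm1}$, and hence lies in $[N,\M]$. By (P3), the same holds for the push along $r$ of any handle for $S_h$. This proves \eqref{eq:chain}. If $N$ is the normal closure of $X$, then $N=[N,\M]\langle X\rangle$, which gives the second formula.

Now suppose that $N\le\I$. Applying \eqref{eq:chain} to $\I$ shows that pushes along elements of $[\I,\Pi]$ lie in $\I$. No nontrivial power of $P(z)=T_a^{\pm1}$ does, so
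\[
[\I,\Pi]\cap\langle z\rangle=1 .
\]
Clearly $C(R)$ acts trivially on $\pi/[N,\pi]$. Conversely, suppose that $f$ acts trivially on this group. Since $[N,\pi]\le[\pi,\pi]$, we have $f\in\I$. For $x\in\Pi$, write $f(x)x^{-1}=rz^j$ with $r\in R$. Then $z^j\in[\I,\Pi]$, so $j=0$. Hence $f\in C(R)$. \qed

\subsection{Proof of Corollary~\ref{cor:class}}

\begin{lemma}\label{lem:displace}
Let $N$ be a normal subgroup of $\M$ of level $R$. Then $R=[E(R),\Pi]$, and $C(R)$ is the set of elements that are central modulo $N$.
\end{lemma}

\begin{proof}
Let $f\in\M$ and $x\in\Pi_h$. Choose $s\in\M$ that moves the support of $f$ off $S_h\cup\rho$. Then $sf^{-1}s^{-1}$ fixes $x$, so
\[
f(x)=[f,s](x).
\]
If $f\in N$, then $[f,s]\in[N,\M]=E(R)$, so $f(x)x^{-1}\in[E(R),\Pi]$. Since $E(R)\le N$, this proves the first claim. If $f$ is central modulo $N$, then $[f,s]\in N$, so $f(x)x^{-1}\in R$. Thus $f\in C(R)$. The converse is part of Theorem~\ref{thm:first}.
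\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:class}]
Every level satisfies $R=[E(R),\Pi]$ by Lemma~\ref{lem:displace}, and a subgroup $R$ satisfying this equation is the level of $E(R)$. Applying the lemma to $N=E(R)$ then shows that $C(R)/E(R)$ is the center of $\M/E(R)$. In particular, every subgroup between $E(R)$ and $C(R)$ is normal. Every normal subgroup arises in this way, by Theorem~\ref{thm:first}. Finally, if $R$ is a level and $E(R)\le N\le C(R)$, then
\[
R=[E(R),\Pi]\le[N,\Pi]\le[C(R),\Pi]\le R ,
\]
so $R$ is the level of $N$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:second}}
The congruence is necessary because $N\le C(R)$. For sufficiency we may assume that $f=1$. Indeed, $f^{-1}f'$ is congruent to the identity on $\Pi_h$, and if $u_0\in N$ agrees with it on $\Pi_h$, then $u=fu_0f^{-1}$ is as required.

So suppose that $f'(x)x^{-1}\in R$ for all $x\in\Pi_h$, and choose $g>h$ with $f'\in\M_g$. Take a subsurface $\Sigma\cong S_h$ disjoint from $S_g\cup\rho$. Join it to $*_g$ by an embedded arc $\zeta_0$ whose interior misses $S_g\cup\rho\cup\Sigma$. Extend $\zeta_0$ along $\rho$ to an arc $\zeta$ ending at $*_h$, and let $Y$ be a regular neighborhood of $S_h\cup\zeta\cup\Sigma$. Let $P:\Pi_g\to\M$ be given by a handle in $\Sigma\cup\zeta_0$.

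By (P1), $f'$ commutes with $P(\Pi_h)$ modulo $E(R)$. It also commutes with $\Mod(\Sigma)$. By (P3) and Proposition~\ref{prop:generate}, it therefore commutes with all of $\Mod(Y)$ modulo $E(R)$.

The subsurfaces $S_h$ and $\Sigma$ are joined, along $\rho$ and $\zeta_0$ respectively, to the point where $\rho$ leaves $Y$. By the change of coordinates principle, some $s\in\Mod(Y)$ takes $S_h$ with its arc to $\Sigma$ with its arc. For $x\in\Pi_h$, the loop $s(x)$ then lies outside the interior of $S_g$, so $f'$ fixes it. The element
\[
u=f's^{-1}(f')^{-1}s
\]
lies in $E(R)\le N$, and $u(x)=f'(x)$ for all $x\in\Pi_h$. \qed

\section{Normal closures in a fixed genus}\label{sec:fixed}

\subsection{Nilpotent quotients of the Torelli group}
Let $\I(c)$ be the kernel of the action of $\M$ on $\pi/\gamma_{c+1}\pi$. Then $\I_g(c)=\I(c)\cap\M_g$ is the $c$th term of the Johnson filtration of $\M_g$, and it contains $\gamma_c\I_g$.

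\begin{lemma}\label{lem:nilpotent}
Let $N\le\I$ be a normal subgroup of $\M$ of level $R$.
\begin{enumerate}
\item If $\pi/[N,\pi]$ is nilpotent, then so is $\I/N$.
\item If $\I/N$ is nilpotent, then there is $c$ such that $P(\gamma_{c+1}\Pi_h)\le N$ for all $h$, and $\I(c)\le C(R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\pi/[N,\pi]$ has class $c$, then Theorem~\ref{thm:first} gives $\I(c)\le C(R)$ and $\gamma_{c+1}\I\le[\I(c),\M]\le N$. This proves (1).

For (2), suppose that $\gamma_k\I\le N$. By (P3), we may assume that $h\ge2$ and that the handle $(a,b,\eta)$ lies in $S_{h+1}$. Put $Q=P(\Pi_h)$ and $H=H_1(S_{h+1};\Z)$. Say that a $Q$-module has \emph{length at most $\ell$} if it has a filtration with $\ell$ steps on whose successive quotients $Q$ acts trivially. By (P2), the filtration $0\subset\Z[a]\subset[a]^\perp\subset H$ shows that $H$ has length at most $3$. In particular $\gamma_3Q\le\I_{h+1}$.

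Johnson \cite{J85} showed that $H_1(\I_{h+1};\Z)$ is an extension of $\wedge^3H$ by the module of Boolean polynomials of degree at most $2$. The latter has a filtration with quotients $\wedge^j(H/2H)$ for $j=0,1,2$. So the length of $H_1(\I_{h+1};\Z)$ is bounded independently of $h$. The module $\gamma_j\I_{h+1}/\gamma_{j+1}\I_{h+1}$ is a quotient of the $j$th tensor power of $H_1(\I_{h+1};\Z)$, so its length is bounded in terms of $j$. Taking repeated commutators with $Q$ now gives
\[
\gamma_{c+1}Q\le\gamma_k\I_{h+1}\le N
\]
for some $c$ depending only on $k$.

Let $f\in\I_h(c)$ and $x\in\Pi_h$. Write $f(x)x^{-1}=rz^j$ with $r\in\gamma_{c+1}\Pi_h$. Then $P(z)^j=P(r)^{-1}[f,P(x)]$ lies in $\I$, so $j=0$. Thus $P(f(x)x^{-1})\in N$. By Corollary~\ref{cor:central}, $f$ is central modulo $N$, and by Lemma~\ref{lem:displace} it lies in $C(R)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fixed}}
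The next statement is \cite[Theorem~G]{CP}, applied to the Torelli groups as in \cite[Section~4]{CP}.

\begin{theorem}[Church--Putman]\label{thm:CP}
Suppose that each compact oriented surface $\Sigma$ with one boundary component is assigned a chain $L_1(\Sigma)\ge L_2(\Sigma)\ge\cdots$ of normal subgroups of $\Mod(\Sigma)$, where $L_1(\Sigma)$ is the Torelli group. Assume the following for all $j$.
\begin{enumerate}
\item Orientation-preserving embeddings $\Sigma\to\Sigma'$ send $L_j(\Sigma)$ into $L_j(\Sigma')$.
\item $[L_1(\Sigma),L_j(\Sigma)]\le L_{j+1}(\Sigma)$.
\item $L_j(\Sigma)/L_{j+1}(\Sigma)$ is finitely generated.
\end{enumerate}
Then for each $j$ there is $B$ such that $L_j(S_g)=\ncl{L_j(S_B)}_g$ for all $g\ge B$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Let $R$ be the level of $N$. By Theorem~\ref{thm:first} we have $C_g=C(R)\cap\M_g$, and $C_g\le\I_g$ because $[N,\pi]\le[\pi,\pi]$. Take $c$ as in Lemma~\ref{lem:nilpotent}, so that $\I_g(c)\le C_g$.

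Any two orientation-preserving embeddings of a compact surface $\Sigma$ with one boundary component into $S$ differ by an element of $\M$. Hence $C(R)$ and $\I(j)$ pull back to well-defined normal subgroups of $\Mod(\Sigma)$. Let $L_j(\Sigma)$ be their product. Condition (1) of Theorem~\ref{thm:CP} is clear. Conditions (2) and (3) hold because they hold for the Johnson filtration. Since $L_c(S_g)=C_g$, there is $B\ge1$ with
\begin{equation}\label{eq:bounded}
C_g=\ncl{C_B}_g\qquad\text{for all }g\ge B .
\end{equation}

Fix a handle for $S_B$ inside $S_{B+1}$, and let $K=\{x\in\Pi_B:P(x)\in N\}$. By Lemma~\ref{lem:nilpotent}, the finitely generated group $\Pi_B/K$ is nilpotent, and hence finitely presented. So $K$ is the normal closure in $\Pi_B$ of finitely many elements $x_1,\dots,x_m$. Each $P(x_i)$ is a finite product of conjugates of elements of $X^{\pm1}$. It follows that $P(K)\le\ncl X_g$ for all large $g$. Fix such a $g>B$.

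If $f\in C_B$ and $x\in\Pi_B$, then $P(f(x)x^{-1})\in E(R)\le N$, so $f(x)x^{-1}\in K$. By Corollary~\ref{cor:central}, $C_B$ is central in $\M_g/\ncl X_g$. By \eqref{eq:bounded}, so is $C_g$. Thus
\[
[C_g,\M_g]\,\langle X\rangle\le\ncl X_g .
\]
The group on the left is normal because $X\subset C_g$, so equality holds.

Finally, $\ncl X_g$ lies between $\gamma_{c+1}\I_g$ and $\I_g$. For large $g$ both of these groups are finitely generated, by Church--Ershov--Putman \cite{CEP} and Johnson \cite{J83}. Subgroups of the finitely generated nilpotent group $\I_g/\gamma_{c+1}\I_g$ are finitely generated, so $\ncl X_g$ is too.
\end{proof}

\section{Bounding multitwists}\label{sec:bp}

\subsection{A simply intersecting pair}
Let $H=H_1(S_g;\Z)$, and let $\tau:\I_g\to\wedge^3H$ be the Johnson homomorphism \cite{J80a}. For $f\in\I_g$ and $x\in\pi_g$, the class of $f(x)x^{-1}$ in $\gamma_2\pi_g/\gamma_3\pi_g=\wedge^2H$ is $\pm\tau(f)(x)$, where
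\[
(p\wedge q\wedge r)(x)=(x\cdot p)\,q\wedge r+(x\cdot q)\,r\wedge p+(x\cdot r)\,p\wedge q .
\]
By \cite[Theorem~2]{J80a}, $e(f)$ is the image of $\tau(f)$ under the map sending $p\wedge q\wedge r$ to $2\big((p\cdot q)r+(q\cdot r)p+(r\cdot p)q\big)$. If $\omega:\wedge^2H\to\Z$ is the intersection form, it follows that
\begin{equation}\label{eq:omega}
\omega\big(\tau(f)(x)\big)=\tfrac12\,x\cdot e(f).
\end{equation}

Fix a four-holed sphere $Z$ in the interior of $S_3$ with connected complement, and two curves $c,y\subset Z$ with geometric intersection number $2$. The commutator
\[
\sigma=[T_c,T_y]\in\I_3
\]
is a simply intersecting pair map; these maps were studied by Childers \cite{Ch}.

\begin{lemma}\label{lem:sip}
Let $N$ be a normal subgroup of $\M$ containing $\sigma$, and let $g\ge3$. Then $[N,\pi]$ contains the kernel of the composite $\gamma_2\pi_g\to\wedge^2H\xrightarrow{\omega}\Z$. In particular, $\pi/[N,\pi]$ is nilpotent and $\Ch_g[0]$ acts trivially on it.
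\end{lemma}

\begin{proof}
We compute in $G=\pi/[N,\pi]$, on which $T_c$ and $T_y$ act as commuting automorphisms. View $Z$ as a disk with three holes, with its outer boundary joined to the basepoint. Choose standard lassos $u,v,w$ around the holes so that $c$ and $y$ are freely homotopic to $uv$ and $vw$. Let $\lambda$ be a loop that follows the arc of $w$ to the third hole and returns through the complement of $Z$. For a sign $\epsilon$ fixed by conventions,
\[
T_y(\lambda)=(vw)^{\epsilon}\lambda,\quad T_c(\lambda)=\lambda,\quad T_c(w)=w,\quad T_c(v)=(uv)^{\epsilon}v(uv)^{-\epsilon}.
\]
The equation $T_cT_y(\lambda)=T_yT_c(\lambda)$ gives $T_c(v)=v$. So $u$ and $v$ commute in $G$. By the change of coordinates principle, \emph{any two lassos that meet only at the basepoint and have linearly independent homology classes commute in $G$.}

Let $\alpha_i,\beta_i$ be standard generators of $\pi_g$, and set $\delta_i=[\alpha_i,\beta_i]$. Generators with different indices commute in $G$, by the previous paragraph. Cutting $S_g$ along the curves of the $\alpha_i$ gives a disk with $2g$ holes, whose standard lassos are
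\[
x_{2i-1}=\alpha_i,\qquad x_{2i}=\beta_i\alpha_i^{-1}\beta_i^{-1}.
\]
The previous paragraph shows that $x_1$ commutes with $x_2x_3$ and with $x_3$. Hence $\alpha_1=x_1$ commutes with $\delta_1=x_1x_2$. Applying the Dehn twist that sends $\alpha_1$ to $\alpha_1\beta_1$ and fixes $\delta_1$, we see that $\beta_1$ also commutes with $\delta_1$. So $\delta_1$, and likewise each $\delta_i$, is central in the image of $\pi_g$. Therefore $\gamma_3\pi_g\le[N,\pi]$.

Write $a_i,b_i$ for the homology classes of $\alpha_i,\beta_i$. The image of $[N,\pi]\cap\gamma_2\pi_g$ in $\wedge^2H$ is invariant under $\Sp(2g,\Z)$, and it contains all products of basis vectors with different indices. It therefore contains $(a_i+a_j)\wedge(b_i-b_j)$ for $i\ne j$, and hence $a_i\wedge b_i-a_j\wedge b_j$. These elements together span $\ker\omega$. The claim about $\Ch_g[0]$ follows from \eqref{eq:omega}.
\end{proof}

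\subsection{Proof of Corollary~\ref{cor:bp}}
By Lemma~\ref{lem:sip} and Theorem~\ref{thm:fixed} with $X=\{\sigma\}$, there is $g_0\ge3$ such that
\begin{equation}\label{eq:ch}
[\Ch_g[0],\M_g]\le\ncl\sigma_g\qquad\text{for all }g\ge g_0 .
\end{equation}

\begin{lemma}\label{lem:sphere}
Let $f$ be a bounding multitwist on $S_g$, no two of whose curves cobound a pair of pants with $\partial S_g$. Each curve $d$ of $f$ is a nonperipheral curve in a four-holed sphere that has connected complement and is disjoint from the other curves of $f$.
\end{lemma}

\begin{proof}
The exponents of the curves homologous to $\pm d$ sum to zero, so there are at least two such curves. They cut $S_g$ into pieces arranged in a cycle. Each piece has positive genus, because the curves are distinct and because of the hypothesis on $\partial S_g$.

Let $V$ be either of the two pieces adjacent to $d$. We choose a nonseparating curve $u$ of $V$ and an arc from $d$ to $u$, both missing the other curves of $f$. If the interior of $V$ contains no curve of $f$, this is possible since $V$ has positive genus. Otherwise, let $u$ be a parallel copy of such a curve that can be reached from $d$ without crossing the others. It does not separate $V$, since a curve separating $V$ is homologous in $S_g$ to $0$ or to $\pm d$.

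The curves $d$ and $u$ and their band sum along the arc bound a pair of pants in $V$. Its complement in $V$ is obtained by cutting along $u$ and then along an arc joining two different boundary components, so it is connected. The union of the two pairs of pants on the two sides of $d$ is a four-holed sphere. Its complement is connected, because the pieces remain joined along the other curves in the cycle.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bp}]
Put $W=\ncl f_g$ and $n=n(f)$, and suppose that the exponents have greatest common divisor $1$. Let $d$ be a curve of $f$. By Lemma~\ref{lem:sphere} and the change of coordinates principle, some conjugate $f'$ of $f$ has $d$ in the position of $c$ and has its other curves outside $Z$. Then
\[
[T_c^{k_d},T_y]=[f',T_y]\in W .
\]
The integers $k$ for which $T_c^k$ commutes with $T_y$ modulo $W$ form a subgroup of $\Z$. It contains every $k_d$, so it contains $1$, and $\sigma\in W$. By \eqref{eq:ch}, $\Ch_g[0]$ is central modulo $W$.

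The homomorphism $e$ is equivariant, so $e(W)=2nH$ and $\Ch_g[2n]=W\cdot\Ch_g[0]$. Therefore $[\Ch_g[2n],\M_g]\langle f\rangle\le W$. The group on the left is normal and contains $f$, so it equals $W$.

For the last statement, note that a common divisor $q$ of the exponents makes $f$ the $q$th power of an element of $\I_g$, so $q$ divides $n$. If $n=1$, the formula therefore applies. It gives $W=\I_g$, since
\begin{equation}\label{eq:perfect}
[\I_g,\M_g]=\I_g\qquad\text{for }g\ge3
\end{equation}
by \cite{J79} and the case $n=1$ of \cite[Theorem~1.1]{CCL}. Conversely, if $W=\I_g$, then $2nH=2H$ and $n=1$.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:gen}}
If $\pi/[N,\pi]$ is trivial, then $\Pi/[N,\Pi]$ is generated by $z$, and $\M$ acts trivially on it. Theorem~\ref{thm:first} gives $N\ge[\M,\M]=\M$. A fixed nonseparating twist then lies in $\ncl X_g$ for all large $g$, and it normally generates $\M_g$. Conversely, $[\M,\pi]=\pi$, since there are mapping classes sending $\alpha_i$ to $\alpha_i\beta_i$, and others sending $\beta_i$ to $\beta_i\alpha_i$. This proves (1).

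Let $X\subset\I$. If $\pi/[N,\pi]$ is abelian, then $\I$ acts trivially on it. Theorem~\ref{thm:first} and \eqref{eq:perfect} give $N=\I$. A fixed genus $1$ bounding pair map then lies in $\ncl X_g$ for all large $g$, and it normally generates $\I_g$ \cite{J79}. Conversely, $[\I,\pi]=[\pi,\pi]$ by Lemma~\ref{lem:sip} and \eqref{eq:omega}, because $e$ maps $\I_g$ onto $2H$. This proves (2). \qed

\section{Closed surfaces and infinite genus}\label{sec:other}

\subsection{Closed surfaces}
We prove part (1) of Corollary~\ref{cor:other}. Capping the boundary maps $\M_g$ and $\I_g$ onto the corresponding groups of the closed surface. The kernel $D$ is the normal closure of a genus $g-1$ bounding pair map \cite[Proposition~5.1]{CCL}, so $e(D)=(2g-2)H$. We must decide when $\ncl f_g\,D=\I_g$. Put $n=n(f)$.

Suppose that this equality holds. Applying $e$ gives $\gcd(n,g-1)=1$. The Torelli group of the closed surface maps equivariantly onto the infinite, finitely generated abelian group $\wedge^3H/H$ \cite{J80a}. It is therefore not normally generated by a proper power of one of its elements, and the exponents have greatest common divisor $1$.

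Conversely, assume both conditions. The curves of $f$ are not isotopic in the closed surface, so no two of them cobound a pair of pants with $\partial S_g$. By Corollary~\ref{cor:bp}, the group $\I_g=\Ch_g[2n]\,D$ is central modulo $\ncl f_g\,D$. Now \eqref{eq:perfect} gives $\ncl f_g\,D=\I_g$. \qed

\subsection{The one-ended surface of infinite genus}
We prove part (2) of Corollary~\ref{cor:other}. The group $\Map(S)$ of all orientation-preserving mapping classes carries the topology in which the pointwise stabilizers of finite sets of curves form a neighborhood basis of the identity. Its normal subgroup $\M$ of compactly supported classes is dense, by a theorem of Patel and Vlamis \cite{PV}.

Let $L$ be a closed normal subgroup, and let $R$ be the level of $L\cap\M$. Then $E(R)\le L\cap\M\le C(R)$. Given $f\in C(R)$, choose $s_h\in\M$ moving the support of $f$ off $S_h$. The elements $[f,s_h]$ lie in $E(R)$ and converge to $f$, so $f\in L$. Hence $L\cap\M=C(R)$, and $R$ is unique by Corollary~\ref{cor:class}. Moreover $[L,\M]\le L\cap\M=C(R)$. Since $\M$ is dense, $\overline{C(R)}$ is normal in $\Map(S)$ and $L$ is central modulo it.

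Finally, let $R$ be any level, and let $f\in\overline{C(R)}\cap\M$. For each curve $d$ there is $f'\in C(R)$ with $f'(d)=f(d)$, and then $[f,T_d]=[f',T_d]\in E(R)$. So $f$ is central modulo $E(R)$, and $f\in C(R)$ by Corollary~\ref{cor:class}. Thus the closed normal subgroup $\overline{C(R)}$ meets $\M$ in $C(R)$. \qed

\begin{thebibliography}{99}

\bibitem{Bass} H. Bass, \emph{$K$-theory and stable algebra}, Publ. Math. IH\'ES \textbf{22} (1964).

\bibitem{CC} D. Calegari and Lvzhou Chen, \emph{Normal subgroups of big mapping class groups}, arXiv:2110.07839.

\bibitem{CCL} Lei Chen, W. Chen and J. Lanier, \emph{The normal closure of a bounding pair map in its mapping class group}, arXiv:2302.11673.

\bibitem{Ch} L. Childers, \emph{Simply intersecting pair maps in the mapping class group}, J. Knot Theory Ramifications \textbf{21} (2012).

\bibitem{Church} T. Church, \emph{Orbits of curves under the Johnson kernel}, Amer. J. Math. \textbf{136} (2014).

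\bibitem{CEP} T. Church, M. Ershov and A. Putman, \emph{On finite generation of the Johnson filtrations}, J. Eur. Math. Soc. \textbf{24} (2022).

\bibitem{CP} T. Church and A. Putman, \emph{Generating the Johnson filtration}, Geom. Topol. \textbf{19} (2015); arXiv:1311.7150.

\bibitem{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{J79} D. Johnson, \emph{Homeomorphisms of a surface which act trivially on homology}, Proc. Amer. Math. Soc. \textbf{75} (1979).

\bibitem{J80a} D. Johnson, \emph{An abelian quotient of the mapping class group $\mathcal I_g$}, Math. Ann. \textbf{249} (1980).

\bibitem{J80b} D. Johnson, \emph{Conjugacy relations in subgroups of the mapping class group and a group-theoretic description of the Rochlin invariant}, Math. Ann. \textbf{249} (1980).

\bibitem{J83} D. Johnson, \emph{The structure of the Torelli group I}, Ann. of Math. \textbf{118} (1983).

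\bibitem{J85} D. Johnson, \emph{The structure of the Torelli group III}, Topology \textbf{24} (1985).

\bibitem{Kl} A. Klukowski, \emph{Congruence subgroup property for nilpotent groups and subsurface subgroups of mapping class groups}, arXiv:2411.06867.

\bibitem{LM} J. Lanier and D. Margalit, \emph{Normal generators for mapping class groups are abundant}, Comment. Math. Helv. \textbf{97} (2022).

\bibitem{PV} P. Patel and N. Vlamis, \emph{Algebraic and topological properties of big mapping class groups}, Algebr. Geom. Topol. \textbf{18} (2018).

\bibitem{PW} A. Putman and B. Wieland, \emph{Abelian quotients of subgroups of the mapping class group and higher Prym representations}, J. Lond. Math. Soc. \textbf{88} (2013).

\end{thebibliography}

\end{document}
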